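\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,framed}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clm}[thm]{Claim}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\head}[1]{\smallskip\noindent\textbf{#1}}

\title{Sparser Directed Preservers and Hopsets\\ from Rigid Path Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kogan and Parter [FOCS 2022] showed how to turn hopsets into approximate distance preservers. With the best hopsets known, their reduction preserves $p$ distances of a directed weighted graph, up to a factor $1+\epsilon$, with $\widetilde O(np^{1/3}+(np)^{2/3})$ edges. We bound both structures by the size of one extremal object, a \emph{rigid path system}, and then bound that object. For $n$-vertex \textbf{directed weighted} graphs with polynomial weights we obtain:
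\begin{itemize}
\item $(1+\epsilon)$-preservers with at most $n^{o(1)}(n+n^{4/5}p^{2/5}+n^{2/5}p^{4/5})$ edges. A sharper form of this bound is within a factor $n^{0.036}$ of optimal for every $p$. It improves polynomially on all previous bounds for $p=n^x$ with $1/2<x<2$, even on those for \emph{reachability} preservers. For $p=n$ the exponent drops from $4/3$ (or $1.293$ for reachability) to $6/5$.
\item $(\beta,\epsilon)$-hopsets with $(n/\beta)^{3/2}n^{o(1)}$ edges for $\beta\ge n^{1/5}$, and with $n^{2-2\sqrt{\lambda(1-\lambda)}+o(1)}$ edges for $\beta=n^\lambda\le n^{1/5}$. This improves the known $\widetilde O(n^2/\beta^3)$ bound for every $0<\lambda<1/3$, even for \emph{shortcut sets}.
\end{itemize}
\end{abstract}

\section{Introduction}

\subsection{Directed Preservers, Hopsets and Missing Spanners}

We study how many edges of a directed graph must be kept in order to maintain approximate distances, and how many must be added in order to realize these distances with few hops. We first recall the structures involved. The graph $G$ is always directed, with $n$ vertices and weights in $[1,W]$.

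\head{Distance Preservers.} Preservers were introduced by Coppersmith and Elkin \cite{CE06}.

\begin{defn}[$(1+\epsilon)$-Preserver]
A subgraph $G^*\subseteq G$ is a $(1+\epsilon)$-preserver for a set $P$ of $p$ vertex pairs if $\dist_{G^*}(u,v)\le(1+\epsilon)\dist_G(u,v)$ for all $(u,v)\in P$.
\end{defn}

Kogan and Parter \cite{KP22b} constructed such preservers with $\widetilde O(np^{2/5}+(np)^{2/3})$ edges. Their reduction, applied to the hopsets of Bernstein and Wein \cite{BW23}, gives $\widetilde O(np^{1/3}+(np)^{2/3})$. This is still the best bound for $p\ge n^{3/4}$ (see \cite{BDH26}). For smaller $p$, Haeupler, Jiang and Saranurak \cite{HJS26} obtain $n^{o(1)}(n+p\sqrt n)$.

\emph{Reachability preservers} \cite{AB18} only have to keep each pair connected, and better bounds are known for them. Bodwin and Le \cite{BL25}, building on Bodwin, Hoppenworth and Trabelsi \cite{BHT23}, proved the bound $O(n+n^{3/4}p^{1/2}+n^{2-\sqrt2+o(1)}p^{1/\sqrt2})$. The best lower bound for both problems is $\Omega(n^{2/(j+1)}p^{(j-1)/j})$, for each fixed integer $j\geq 1$ \cite{CE06,AB18}.

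\head{Hopsets.} Hopsets \cite{Coh00} and their reachability version, \emph{shortcut sets} \cite{Tho92}, add edges rather than remove them.

\begin{defn}[$(\beta,\epsilon)$-Hopset]
A set $H$ of new edges, each weighted by the distance between its endpoints, is a $(\beta,\epsilon)$-hopset if for every reachable pair $(u,v)$ the graph $G\cup H$ has a $u$-$v$ path with at most $\beta$ edges and length at most $(1+\epsilon)\dist_G(u,v)$.
\end{defn}

The best size bound known is $\widetilde O(n^2/\beta^3+(n/\beta)^{3/2})$. It is due to Kogan and Parter \cite{KP22a} for shortcut sets and to Bernstein and Wein \cite{BW23} for hopsets. See \cite{BH23,HXX25} for lower bounds.

\head{Missing Spanners.} The reduction of \cite{KP22b} passes through the following structure, which is studied further in \cite{KP25}.

\begin{defn}[$\beta$-Missing Spanner]
A subgraph $G'\subseteq G$ is a $\beta$-missing $(1+\epsilon)$-spanner if every reachable pair $(u,v)$ has a path in $G$ of length at most $(1+\epsilon)\dist_G(u,v)$ with at most $\beta$ edges outside $G'$.
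\end{defn}

Adding the missing edges of $p$ pairs turns $G'$ into a preserver with $|G'|+p\beta$ edges.

\subsection{New Results}

We assume $W\le n^{O(1)}$ and $n^{-o(1)}\le\epsilon\le1$. Larger weights cost a factor $O(\log(nW))$ in size, and some dependence on $W$ is necessary \cite{HXX25}. Taking unit weights gives the corresponding results for reachability.

\head{From Rigid Path Systems to Missing Spanners and Hopsets.} Our main theorem gives one tradeoff for both structures.

\begin{thm}[\textbf{Missing Spanners and Hopsets}]\label{thm:main}
Fix $\lambda\in(0,1/2]$ and let $\beta=n^\lambda$. Every $n$-vertex directed weighted graph has a $\beta$-missing $(1+\epsilon)$-spanner and a $(\beta,\epsilon)$-hopset, each with at most $n^{2-2\sqrt{\lambda(1-\lambda)}+o(1)}$ edges.
\end{thm}

\head{New Directed Preservers.} Optimizing over $\beta$ improves Theorem 1.2 of \cite{KP22b} and its successors.

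\begin{thm}[\textbf{$(1+\epsilon)$ Directed Preservers}]\label{thm:pres}
Any $p=n^x$ pairs in an $n$-vertex directed weighted graph have a $(1+\epsilon)$-preserver with at most $n^{\psi(x)+o(1)}$ edges, where $\psi(x)=1$ for $x\le1/2$ and
\[
\psi(x)=\frac{4+4x-2\sqrt{3x-1-x^2}}{5}\qquad\text{for }1/2\le x\le2 .
\]
In particular, $n^{o(1)}(n+n^{4/5}p^{2/5}+n^{2/5}p^{4/5})$ edges suffice.
\end{thm}

For every fixed $x\in(1/2,2)$ this is polynomially smaller than the bounds above, including those for reachability. Table \ref{tab} lists some values.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
 & $p=n^{2/3}$ & $p=n$ & $p=n^{3/2}$\\ \hline
$(1+\epsilon)$-preservers \cite{KP22b,BW23,HJS26} & $1.167$ & $1.333$ & $1.667$\\
Reachability preservers \cite{BHT23,BL25} & $1.083$ & $1.293$ & $1.646$\\
\textbf{New}, for both problems & $\mathbf{1.035}$ & $\mathbf{1.200}$ & $\mathbf{1.553}$\\
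Lower bound \cite{CE06,AB18} & $1.000$ & $1.167$ & $1.536$\\ \hline
\end{tabular}
\caption{The exponent of $n$ in the size of directed preservers, rounded.}\label{tab}
\end{table}

\head{New Directed Hopsets.} Landmark sampling, as in \cite{KP22b}, extends the case $\lambda=1/5$ to larger hopbounds.

\begin{thm}[\textbf{Directed Hopsets}]\label{thm:hop}
Fix $\lambda\in[1/5,1)$ and let $\beta=n^\lambda$. Every $n$-vertex directed weighted graph has a $(\beta,\epsilon)$-hopset with at most $(n/\beta)^{3/2}n^{o(1)}$ edges.
\end{thm}

This size was previously known only for $\beta\ge n^{1/3}$. Together, Theorems \ref{thm:main} and \ref{thm:hop} improve the tradeoff of \cite{KP22a,BW23} for all $0<\lambda<1/3$.

\subsection{Technical Overview}

\head{New Notion: Rigid Path Systems.} A family of paths is \emph{rigid} if no long piece of a path can be replaced, at almost the same length, by a few pieces of the other paths. This is a metric relaxation of the bridge-free path systems of \cite{BHT23}.

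\head{Rigid Path Systems $\to$ Hopsets and Missing Spanners.} We keep a path for every pair. In each round we sample some of the paths and shortcut them, as is done with chains in \cite{KP22a}. The parts of the sampled paths that cannot be rerouted through the rest of the sample form a rigid system. If the sample is larger than any rigid system, then a typical sampled path can be rerouted, and by symmetry so can a typical unsampled path. This is a leave-one-out argument in the style of Clarkson \cite{Cla95}.

\head{The Size of Rigid Systems.} Suppose the paths have $r^L$ vertices, the degrees are $r^D$, and there are $r^N$ vertices. We prove that
\[
N\ge 2L+D+2\sqrt{LD}.
\]
A system that violates this by the largest margin is \emph{spread}, with two exponents $k$ and $b$: a subsystem with relative path size $\theta$ and relative degree $\sigma$ occupies at least a $\theta^{k+1}\sigma^b$ fraction of the vertices. The bound follows once we show that $b\ge k/(k-1)$.

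For intuition, consider reachability. A vertex $v$ is in the \emph{shell} of $x$ if $x$ reaches $v$, but typically does not reach the end of a random walk that goes backward from $v$ for a $\theta$ fraction of a path's length. A shell contains about a $\theta$ fraction of the vertices. We say that $x$ \emph{sees} a path if much of the path lies in its shell. Rigidity and spreadness imply that, for a suitable $\theta$, many paths are seen from a $\theta^k$ fraction of the vertices.

Now suppose these paths are seen from a fraction $\sigma$. Then some $x$ sees a $\sigma$ fraction of the paths. They all lie in its shell, so they form a subsystem of relative degree $\sigma/\theta$. By spreadness, walking backward inside this subsystem from one of its paths can end at a $(\sigma/\theta)^b$ fraction of all vertices. The key point is that each such endpoint lies between $x$ and the path, and therefore sees the path too. If $b(k-1)<k$, then iterating $\sigma\mapsto(\sigma/\theta)^b$ drives $\sigma$ from $\theta^k$ to above $\theta$. This is impossible, because degrees cannot grow in a subsystem.

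Recursion on dense subsystems also underlies \cite{BHT23,BL25}, where the subsystems come from the paths that meet a random base path. Our analysis of the walks uses the entropy-increment method of \cite{KV83,BDKY15}. The shells were suggested by cap coverings of convex bodies \cite{BL88}.

\head{A Concluding Remark.} We do not determine the optimal size. In the notation above, the lower bound constructions correspond to $2\sqrt{2LD}$ in place of $2\sqrt{LD}$. We also do not improve the hopbound $n^{1/3}$ of linear-size hopsets. By the proof of Theorem \ref{thm:hop}, any polynomial improvement of Theorem \ref{thm:main} at $\lambda=1/5$ would do so.

\subsection{Preliminaries}

A \emph{path system} $S=(V,\Pi)$ consists of a vertex set $V$ and a finite family $\Pi$ of \emph{paths}. A path $q$ is a nonempty sequence of distinct vertices with strictly increasing nonnegative integer \emph{times} $\tau_q(v)$. An \emph{incidence} is a pair $(v,q)$ with $v\in q$, and the \emph{size} $\|S\|$ is the number of incidences. The \emph{degree} $\deg(v)$ is the number of paths containing $v$. The average degree is $\|S\|/|V|$, and the average path size is $\|S\|/|\Pi|$.

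If $u$ comes $h$ positions before $v$ on $q$, then $(u,v)$ is a \emph{segment} of $q$ with $h$ \emph{hops} and \emph{length} $\tau_q(v)-\tau_q(u)$. A \emph{route} is a sequence of segments, each starting where the previous one ends. Its length is the sum of their lengths.

\begin{defn}[Rigid Path System]
$S$ is \emph{$\epsilon$-rigid} if the following holds for every path $q$ and every segment $(u,v)$ of $q$, with $h$ hops and length $\Delta$. Every $u$-$v$ route made of at most $h/4$ segments of paths other than $q$ has length greater than $(1+\epsilon)\Delta$.
\end{defn}

Any set $F$ of incidences defines a subsystem, with vertex set $V(F)$ and path set $\Pi(F)$. Subsystems of an $\epsilon$-rigid system are $\epsilon$-rigid.

\begin{obs}\label{obs:triv}
A rigid system satisfies $\|S\|\le4|\Pi|+|V|^2$.
\end{obs}
\begin{proof}
A path $q$ has at least $|q|-4$ segments with four hops. No ordered pair is such a segment of two paths, since the shorter of the two segments would violate rigidity for the other.
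\end{proof}

Finally, we can \emph{shortcut} a directed path with $h$ edges by adding $O(h\log (2h))$ edges, so that each of its subpaths is matched by at most two new edges of the same total length. To do this, join every vertex to or from the middle vertex and recurse on both halves (see \cite{Ras10}).

\section{The Key Reduction: Rigid Path Systems $\to$ Hopsets and Missing Spanners}

\begin{lem}\label{lem:red}
Let $\beta\ge2$ and $\epsilon'=\epsilon/(64\log_2n)$. Let $U\ge1$ bound the size of every $\epsilon'$-rigid system with at most $n$ vertices, times at most $20n/\epsilon$, and average path size at least $\beta/16$. Then $G$ has a $\beta$-missing $(1+\epsilon)$-spanner and a $(\beta,\epsilon)$-hopset, each with $O(U\log^2n\log(nW))$ edges.
\end{lem}

We treat the $O(\log(nW))$ distance scales separately and take the union of the outputs. For the pairs at distance in $[\Delta,2\Delta)$, round all weights up to multiples of $\epsilon\Delta/(4n)$ and use this quantity as the unit. Their distances grow by a factor of at most $1+\epsilon/4$ and become integers bounded by $9n/\epsilon$. It now suffices to achieve stretch $1+\epsilon/2$.

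The algorithm maintains a subgraph $G'$, a set $H$ of new edges, and for each pair $j$ a simple path $P_j$ in $G\cup H$. The pair is \emph{active} if $P_j$ has $|P_j|>\beta$ edges. Let $M$ be the sum of $|P_j|$ over the active pairs.

Let $R$ be a set of active pairs. A subpath of $P_j$ with $h$ edges is \emph{replaceable} if its endpoints are joined by a concatenation of at most $h/4$ subpaths of paths $P_i$, $i\in R\setminus\{j\}$, whose length is at most $1+\epsilon'$ times its own. Let $K_j$ be the set of edges of $P_j$ that lie in no replaceable subpath.

\begin{framed}
\noindent\textbf{Algorithm $\mathsf{SampleAndReroute}$}

\noindent Start with $G'=H=\emptyset$ and with shortest paths $P_j$. While there are active pairs:
\begin{enumerate}
\item If $M\le16U$, let $R$ contain all active pairs. Otherwise, put each active pair in $R$ independently with probability $\pi=16U/M$, and resample until
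\[
\textstyle\sum_{i\in R}|P_i|\le64U\qquad\text{and}\qquad\sum_{j\text{ active}}|K_j|\le M/2 .
\]
\item For each $i\in R$, add the $G$-edges of $P_i$ to $G'$, and add to $H$ the edges that shortcut $P_i$. The new $P_i$ consists of at most two of these edges.
\item For each active $j\notin R$, choose edge-disjoint replaceable subpaths that cover at least $(|P_j|-|K_j|)/2$ edges. Reroute them through the new edges of $H$ and remove cycles.
\end{enumerate}
\end{framed}

The choice in Step 3 exists because a minimal cover by intervals splits into two families of disjoint intervals. We next show that Step 1 terminates.

\begin{clm}
Each sample in Step 1 is accepted with probability at least $1/2$.
\end{clm}
\begin{proof}
For each $j\in R$ with $K_j\ne\emptyset$, form a path from the tails of the edges in $K_j$. The time of a vertex is its distance from the start of $P_j$. These paths form an $\epsilon'$-rigid system. Indeed, a route violating rigidity for a segment $(u,v)$ would make the subpath of $P_j$ from $u$ to $v$ replaceable, yet the first edge of that subpath is in $K_j$. By the choice of $U$,
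\[
\textstyle\sum_{j\in R}|K_j|\le U+|R|\beta/16 .
\]
The set $K_j$ is independent of the event $j\in R$, and $\E|R|\le\pi M/\beta$. Taking expectations gives $\pi\,\E\sum_j|K_j|\le U+\pi M/16$, that is, $\E\sum_j|K_j|\le M/8$. Also, $\E\sum_{i\in R}|P_i|=16U$. By Markov's inequality, each condition fails with probability at most $1/4$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:red}]
Rerouting a subpath at least halves its number of edges. Hence each round decreases $M$ by at least $(M-\sum_j|K_j|)/4\ge M/8$, or ends the algorithm. There are thus at most $16\log_2n$ rounds, and each adds $O(U\log n)$ edges. The total stretch is at most $(1+\epsilon')^{16\log_2n}\le1+\epsilon/2$, which also keeps all times below $20n/\epsilon$.

At the end every $P_j$ has at most $\beta$ edges. So $H$ is a hopset, once its weights are lowered to true distances. As in \cite{KP22b}, induction on the rounds shows that each edge of $H$ expands into a walk of the same length in $G'$. Expanding $P_j$ gives a walk in $G$ with at most $\beta$ edges outside $G'$, so $G'$ is a missing spanner.
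\end{proof}

\section{New Bounds for Rigid Path Systems}

Call $(N,L,D)$ with $L,D>0$ \emph{feasible} if, along some sequence of reals $r\to\infty$, there are $r^{-o(1)}$-rigid systems with times at most $r^{O(1)}$, at most $r^{N+o(1)}$ vertices, average path size at least $r^{L-o(1)}$, and average degree at least $r^{D-o(1)}$. Replacing $r$ by a power of $r$ shows that positive multiples of feasible triples are feasible.

\begin{thm}\label{thm:rigid}
Every feasible triple satisfies $N\ge f(L,D):=2L+D+2\sqrt{LD}$.
\end{thm}

\subsection{Counterexamples $\to$ Spread Systems}

We start with a cleaning step, proved in Appendix \ref{app}.

\begin{lem}\label{lem:reg}
Every feasible triple is witnessed by a sequence of systems that are \emph{regular} in the following sense.
\begin{itemize}
\item[(R1)] Every path has at least $r^{L-o(1)}$ vertices. Every degree is at least $d$, where $d\ge r^{D-o(1)}$ and $\|S\|/d\le r^{N+o(1)}$.
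\item[(R2)] There are $T$ and $\gamma_0=r^{-o(1)}\le 1$ such that, on every path, all times differ by at most $T$, and the times of two independent uniform vertices differ by at least $\gamma_0T$ with probability $1-o(1)$.
\end{itemize}
\end{lem}

By Observation \ref{obs:triv}, these systems have size $r^{O(1)}$. Let $\mu$ be the uniform probability measure on the incidences. We also write $\mu$ for its marginals on vertices and on paths, so $\mu(v)=\deg(v)/\|S\|$ and $\mu(q)=|q|/\|S\|$.

\begin{defn}[Spread System]
Let $Y=(k+2)^2$. A system is \emph{$(k,b,\eta)$-spread} if, for every nonempty set $F$ of incidences and all $y_1,y_2\in[0,Y]$,
\[
\mu(F)\ge r^{-y_1}\mu(\Pi(F))\ \text{ and }\ \mu(F)\ge r^{-y_2}\mu(V(F))
\quad\Longrightarrow\quad
\mu(V(F))\ge r^{-(k+1)y_1-by_2-\eta}.
\]
\end{defn}

\begin{prop}\label{prop:core}
Let $k\ge1$ and $b\ge0$ satisfy $b(k-1)<k$. There is $\eta>0$ such that no regular sequence with $L,D\ge2Y$ consists of $(k,b,\eta)$-spread systems.
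\end{prop}

We first derive the theorem from this proposition.

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Suppose that some feasible triple has $N<f(L,D)$. Put $\phi(L,D)=f(L,D)\,(D/(L+D))^\sigma$. If $\sigma>0$ is small enough, the infimum $\kappa$ of $N/\phi(L,D)$ over feasible triples is less than $1$. Every feasible triple has $N\ge L$, and $N\ge D$ by Observation \ref{obs:triv}. So along a minimizing sequence $D/L$ stays bounded away from $0$ and $\infty$. We may therefore assume that $(L,D)$ converges in direction to some $(L^*,D^*)$ with positive coordinates.

Let $(a,b)=\kappa\nabla\phi(L^*,D^*)$ and $k=\max\{1,a-1\}$. We have $b\ge0$, and homogeneity gives $aL^*+bD^*=\kappa\phi(L^*,D^*)<f(L^*,D^*)$. It follows that $b(k-1)<k$. Otherwise $k>1$ and
\[
aL^*+bD^*\ge2L^*+D^*+(k-1)L^*+D^*/(k-1)\ge f(L^*,D^*).
\]
Take $\eta$ from Proposition \ref{prop:core}. Scale the minimizing sequence so that $L+D$ is a large constant, and take a late term. Since $\nabla\phi$ is continuous and invariant under scaling, we get a feasible triple with the following properties: $L,D\ge2Y$, $N\le\kappa\phi(L,D)+\eta/3$, and $\kappa\nabla\phi$ is coordinatewise within $\eta/(6Y)$ of $(a,b)$ on $[L-Y,L]\times[D-Y,D]$. Thus, for $y_1,y_2\in[0,Y]$, every feasible triple $(N',L-y_1,D-y_2)$ has
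\begin{equation}\label{eq:min}
N'\ge\kappa\phi(L-y_1,D-y_2)\ge N-(k+1)y_1-by_2-2\eta/3 .
\end{equation}

Take a regular sequence for $(N,L,D)$. By Proposition \ref{prop:core}, spreadness fails for infinitely many $r$. Pass to a subsequence on which the violating $y_1,y_2$ converge. By (R1), the violating subsystems have average path size at least $r^{L-y_1-o(1)}$, average degree at least $r^{D-y_2-o(1)}$, and at most $\mu(V(F))\|S\|/d\le r^{N-(k+1)y_1-by_2-\eta+o(1)}$ vertices. This contradicts \eqref{eq:min}.
\end{proof}

The rest of the section proves Proposition \ref{prop:core}. Assume that we have a regular sequence of $(k,b,\eta)$-spread, $\epsilon$-rigid systems, where $\epsilon=r^{-o(1)}\le1$ and $L,D\ge2Y$. The constant $\eta$ is sufficiently small in terms of $k$ and $b$. Constants hidden in $O(\eta)$ depend only on $k$ and $b$. All statements are for large $r$, and we pass to subsequences when convenient.

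\subsection{Backward Walks}

Give a segment of length $\Delta$ the \emph{weight} $\Delta/T+\omega$, where $\omega=r^{-k-2}$. Let $\rho(u,v)$ be the minimum of $3$ and the least weight of a $u$-$v$ route, with $\rho(u,u)=0$. Then $\rho$ satisfies the triangle inequality. The term $\omega$ ensures that light routes have few segments.

Let $F$ be a nonempty set of incidences. Write $\deg_F(v)$ for degrees in $F$, and $q_F$ for the part of $q$ that lies in $F$. We call $F$ \emph{$y$-even} if
\[
\mu(F)\ge r^{-o(1)}\mu(\Pi(F))\qquad\text{and}\qquad r^{-y}\le\frac{\deg_F(v)}{\deg(v)}\le2r^{-y}\ \text{ for all }v\in V(F).
\]
The set of all incidences is $0$-even.

For such an $F$ and $t\in[\eta,k+1]$, we define a random walk with $s=\lceil r^\eta\rceil$ steps. At a vertex $v$, the walk stays put with probability $1/2$. Otherwise it picks a uniform path $q$ with $(v,q)\in F$, and moves to a uniform one of the $\lceil r^{-t-\eta}|q_F|\rceil$ vertices that cyclically precede $v$ on $q_F$. Let $B^F_t(v)$ be the endpoint of the walk from $v$. We omit $F$ when it contains all incidences. Cyclic shifts permute $F$, so the distribution $\mu_F(v)=\deg_F(v)/|F|$ is stationary.

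The \emph{cost} of a move is the weight of the segment it traverses backward, or $3$ if it wraps around. The cost of a walk is the sum over its moves, so it bounds $\rho(B^F_t(v),v)$. For a fixed path and a shift by $j$ positions, the costs from all starting vertices sum to at most $4j+\omega|q_F|$. The average of $|q_F|$ is at least $r^{L-o(1)}$. So a stationary step has expected cost $O(r^{-t-\eta})$, and
\begin{equation}\label{eq:cost}
\text{the walk from }v\sim\mu_F\text{ has expected cost }O(r^{-t}).
\end{equation}

\begin{lem}[Walks Rarely Change Distances]\label{lem:thin}
Let $v\sim\mu$ and $z=B_t(v)$. For every vertex $x$ and every $g>0$, each of $|\rho(x,v)-\rho(x,z)|$ and $|\rho(z,x)-\rho(v,x)|$ is at least $g$ with probability $O(r^{-t}/g)$.
\end{lem}
\begin{proof}
Both differences have mean zero, as $z\sim\mu$. Both are at most $\rho(z,v)$. Hence their expected absolute values are at most $2\E\rho(z,v)$. Now use \eqref{eq:cost} and Markov's inequality.
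\end{proof}

The next lemma is our only use of spreadness. It says that the endpoint of a walk reveals little about the path on which the walk started.

\begin{lem}[Walks Spread Out]\label{lem:cloud}
Let $F$ be $y$-even with $0\le y\le Y-1$. Let $(v,q)$ be uniform in $F$ and let $z=B^F_t(v)$. With probability at least $1-r^{-\eta/4}$,
\[
\Pr[z\mid q]\le r^{kt+by+O(\eta)}\mu(z).
\]
\end{lem}
\begin{proof}
We first show that one more step barely changes the law of $z$. Let $Q$ be the transition matrix, let $w_0,w_1,\dots$ be the stationary walk, and let $\mathsf H_i$ be the entropy of $w_i$ given $w_0$, in nats. The increment $\mathsf H_i-\mathsf H_{i-1}$ equals the mutual information $I(w_1;w_i\mid w_0)$, which is nonincreasing in $i$ by data processing. Therefore
\[
\E\,\mathrm{KL}\big(Q^{s-1}(w_1,\cdot)\,\big\|\,Q^s(w_0,\cdot)\big)=\mathsf H_s-\mathsf H_{s-1}\le(\ln|V|)/s .
\]
Condition the first step on staying, and separately on moving, and apply Pinsker's inequality. If $v'$ is a uniform one of the allowed predecessors of $v$ on $q_F$, we find that $Q^s(v,\cdot)$ and $Q^s(v',\cdot)$ have expected total variation distance at most $r^{-\eta/2+o(1)}$. So, except with probability $r^{-\eta/2+o(1)}$,
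\begin{equation}\label{eq:sat}
\Pr[z\mid v]\le2\,\E_{v'}Q^s(v',z)\le2r^{t+\eta}\Pr[z\mid q].
\end{equation}
The second inequality holds because $v'$ ranges over at least an $r^{-t-\eta}$ fraction of $q_F$.

Put $\Gamma(v,z)=\Pr[z\mid v]/\mu_F(z)$ and $\Gamma(q,z)=\Pr[z\mid q]/\mu_F(z)$. Except with probability $2/r$, both lie in $[1/r,\|S\|]$. Except with probability $r^{-\eta+o(1)}$, we have $|q_F|\ge r^{-\eta}|q|$.

Suppose that the claimed bound fails with probability greater than $r^{-\eta/4}$. By dyadic pigeonholing, there are numbers $A,A'$ and a value of $z$ such that, given $z$, the following all hold with probability at least $r^{-\eta/3}$: the bound fails, \eqref{eq:sat} holds, $|q_F|\ge r^{-\eta}|q|$, $\Gamma(v,z)\in[A,2A]$, and $\Gamma(q,z)\in[A',2A']$. In particular, $A/A'\le4r^{t+\eta}$. Let $F'$ be the set of incidences $(v,q)$ for which these conditions hold.

Given $z$, an incidence $(v,q)$ has probability $\Gamma(v,z)/|F|$, so $|F'|\ge r^{-\eta/3}|F|/(2A)$. Both $\Gamma(v,z)$ and $\Gamma(q,z)$ average to $1$ over $F$. Hence at most $|F|/A$ incidences of $F$ lie at $V(F')$, and at most $|F|/A'$ lie on $\Pi(F')$. This gives
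\[
\mu(F')\ge r^{-\eta/2}\frac{\mu(F)}{A},\qquad
\mu(V(F'))\le r^{y}\frac{\mu(F)}{A},\qquad
\mu(\Pi(F'))\le r^{\eta}\frac{\mu(F)}{A'} .
\]
Apply spreadness with $r^{y_1}=r^{3\eta/2}A/A'$ and $y_2=y+\eta/2$. Here $y_1\ge0$, because $\mu(F')\le\mu(\Pi(F'))$. We get $r^y\mu(F)/A\ge(A'/A)^{k+1}r^{-by-O(\eta)}$, and so
\[
A'\le r^y\mu(F)\,(A/A')^k\,r^{by+O(\eta)}\le r^y\mu(F)\,r^{kt+by+O(\eta)}.
\]
For $q\in\Pi(F')$ we have $\Pr[z\mid q]\le2A'\mu_F(z)\le4A'r^{-y}\mu(z)/\mu(F)$. So the claimed bound holds for these paths, provided its hidden constant is large enough. This is a contradiction.
\end{proof}

We will use the lemma through the following remark. Suppose that $X$ is independent of $z$ given $q$, and let $z^*\sim\mu$ be independent of everything else. Then for every event $\mathcal E$ and every $A$,
\begin{equation}\label{eq:swap}
\Pr\big[\mathcal E(q,X,z)\text{ and }\Pr[z\mid q]\le A\mu(z)\big]\le A\cdot\Pr[\mathcal E(q,X,z^*)].
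\end{equation}

\subsection{Rigidity $\to$ Shells}

Fix constants $1/(2k)=t_0<t_1<\dots<t_I=k+1$ with consecutive gaps at most $\eta$. Put
\[
\gamma=\epsilon\gamma_0/4,\qquad\delta=\gamma/\log r,\qquad c_j=\delta/(\log r)^{2j+1}.
\]
For fixed $j$, all three are $r^{-o(1)}$. Lemma \ref{lem:start} will select a value $t$ among the $t_i$.

\begin{defn}[Shells]
The \emph{$j$-shell} $\Sigma_j(x)$ of a vertex $x$ is the set of vertices $v$ with
\[
\rho(x,v)\le3\delta\qquad\text{and}\qquad\Pr\big[\rho(x,B_t(v))\ge\gamma/I-3j\delta\big]\ge1/2 .
\]
We say that $x$ \emph{$j$-sees} a path $q$ if $\Sigma_j(x)$ contains at least $c_j|q|$ vertices of $q$ whose times lie in an interval of length $\delta T$.
\end{defn}

Shells have two properties. For fixed $j$, Lemma \ref{lem:thin} shows that they are thin:
\begin{equation}\label{eq:thin}
\mu(\Sigma_j(x))\le r^{-t+o(1)}.
\end{equation}
Also, the inequality $\rho(z,w)\ge\rho(x,w)-\rho(x,z)$ shows that they are inherited:
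\begin{equation}\label{eq:inherit}
z,v\in\Sigma_j(x)\ \text{ and }\ \rho(z,v)\le3\delta\quad\Longrightarrow\quad v\in\Sigma_{j+1}(z).
\end{equation}

\begin{lem}[Many Paths Are Seen]\label{lem:start}
For some $t\in\{t_0,\dots,t_{I-1}\}$ there is a set of paths of measure $\Omega(1)$, each of which is $0$-seen from a vertex set of measure at least $r^{-kt-O(\eta)}$.
\end{lem}
\begin{proof}
Choose $q\sim\mu$ and two independent uniform vertices $u,v$ of $q$. Let $\Delta=(\tau_q(v)-\tau_q(u))/T$. By (R2), $\Delta\ge\gamma_0$ with probability $1/2-o(1)$. Using independent walks, let $a=B_1(u)$ and $z_i=B_{t_i}(v)$. By \eqref{eq:cost} and Lemma \ref{lem:cloud}, with probability $1-o(1)$ all these walks cost at most $\delta$, and
\[
\Pr[z_0\mid q]\le r^{2/3}\mu(z_0),\qquad\Pr[a\mid q]\le r^{k+1/2}\mu(a).
\]
We claim that, except with probability $o(1)$, the condition $\Delta\ge\gamma_0$ implies the following three bounds.

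\emph{(i) $\rho(u,z_0)\ge\Delta+3\gamma$.} Fix in advance a lightest route for every pair of vertices at $\rho$-distance less than $3$. Each has at most $3/\omega$ segments. If (i) fails, then the fixed route from $u$ to $z_0$, followed by the reversed walk from $z_0$ to $v$, has at most $4/\omega$ segments and length at most $(1+\epsilon)\Delta T$. Except with probability $o(1)$, the segment $(u,v)$ has at least $|q|/r\ge16/\omega$ hops. Rigidity then forces this route to use $q$. The walk picks $q$ with probability at most $s/d=o(1)$. Given $u$, the path $q$ is uniform among at least $d$ paths. So the fixed route from $u$ to an independent $z^*$ uses $q$ with probability at most $3/(\omega d)$. By \eqref{eq:swap}, the probability for $z_0$ is at most $3r^{2/3}/(\omega d)+o(1)=o(1)$.

\emph{(ii) $\rho(a,z_0)\ge\Delta+2\gamma$.} By Lemma \ref{lem:thin}, $|\rho(a,z^*)-\rho(u,z^*)|\ge\gamma$ with probability at most $r^{-1+o(1)}$. By \eqref{eq:swap}, the probability with $z_0$ in place of $z^*$ is $o(1)$. Now use (i).

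\emph{(iii) $\rho(a,z_I)<\Delta+\gamma$.} By Lemma \ref{lem:thin}, $|\rho(z^*,z_I)-\rho(z^*,v)|\ge\gamma/2$ with probability at most $r^{-k-1+o(1)}$. By \eqref{eq:swap}, the probability with $a$ in place of $z^*$ is $o(1)$. Now use $\rho(a,v)\le\Delta+2\delta$.

\smallskip
We next locate the scale at which the behavior changes from (ii) to (iii). Let $g_i=(2-i/I)\gamma$. Given $q,u,a$, say that $v$ \emph{escapes at level $i$} if $\rho(a,z_i)\ge\Delta+g_i$ with conditional probability at least $1/2$. By (ii) and (iii), with probability at least $1/2-o(1)$ the vertex $v$ escapes at level $0$ but not at level $I$. So there is an $i$ such that, with probability at least $1/(3I)$, it escapes at level $i$ but not at level $i+1$. Put $t=t_i$.

For a set of paths $q$ of measure at least $1/(6I)$, we can therefore fix $u$ and $a$ so that at least $|q|/(6I)$ vertices of $q$ have this property. Among them, choose a set $Z$ of at least $\delta|q|/(12I)$ vertices whose times lie in an interval of length $\delta T$. Write $\Delta(v)$ for the value of $\Delta$ at $v$.

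Suppose that $v_1$ is in the first half of $Z$, and that a vertex $x$ satisfies
\begin{equation}\label{eq:x}
\rho(x,v_1)\le\delta\qquad\text{and}\qquad\rho(a,x)<\Delta(v_1)+g_{i+1}.
\end{equation}
Every $v$ in the second half of $Z$ has $\rho(x,v)\le3\delta$. Also, with probability at least $1/2$,
\[
\rho(x,B_t(v))\ge\rho(a,B_t(v))-\rho(a,x)\ge g_i-g_{i+1}=\gamma/I .
\]
Hence $x$ $0$-sees $q$.

It remains to count such vertices $x$. Take $v_1$ uniform on $q$ and $x=B_{t_{i+1}}(v_1)$. With probability at least $r^{-o(1)}$, the vertex $v_1$ is in the first half of $Z$ and the second condition in \eqref{eq:x} holds. By \eqref{eq:cost}, Lemma \ref{lem:cloud} and Markov's inequality, all paths outside a set of measure $o(1)$ have the following property. Except with conditional probability $r^{-\eta/10}$, we have $\rho(x,v_1)\le\delta$ and $\Pr[x\mid q]\le r^{kt+O(\eta)}\mu(x)$. For such a path, the vertices that $0$-see it have measure at least $r^{-kt-O(\eta)}$.
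\end{proof}

\subsection{Shells $\to$ More Shells}

From now on $t$ is the value given by Lemma \ref{lem:start}.

\begin{lem}[Growth]\label{lem:grow}
Fix $j$ and $\alpha\le k(k+1)+1$. Let $\Pi'$ be a set of paths of measure $\Omega(1)$, each $j$-seen from a vertex set of measure at least $r^{-\alpha}$. Then $\alpha\ge t$, and some path in $\Pi'$ is $(j+1)$-seen from a vertex set of measure at least $r^{-b(\alpha-t)-O(\eta)}$.
\end{lem}
\begin{proof}
By averaging, some vertex $x$ $j$-sees a subset of $\Pi'$ of measure $\Omega(r^{-\alpha})$. For each path in this subset, take the incidences that witness this, and let $F_0$ be their union. Then
\[
\mu(F_0)\ge c_j\,\mu(\Pi(F_0))\ge r^{-\alpha-o(1)},
\]
while $\mu(V(F_0))\le r^{-t+o(1)}$ by \eqref{eq:thin}. Since $\mu(F_0)\le\mu(V(F_0))$, we have $\alpha\ge t$.

Discard the vertices $v$ for which $\deg_{F_0}(v)/\deg(v)$ is less than $\mu(F_0)/(2\mu(V(F_0)))$. This loses at most half of $F_0$. Group the other vertices dyadically by this ratio, and keep the group with the most incidences. We obtain a $y$-even set $F\subseteq F_0$ with $0\le y\le\alpha-t+o(1)$ and $\mu(F)=\Omega(\mu(F_0)/\log r)$.

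Let $(v_1,q)$ be uniform in $F$ and let $z=B^F_\eta(v_1)$. With probability at least $1/2-o(1)$, all of the following hold.
\begin{itemize}
\item The vertex $v_1$ is in the first half of $q_F$.
\item $|q_F|\ge3c_{j+1}|q|$. Indeed, the other paths carry incidences of $F$ of measure at most $3c_{j+1}\mu(\Pi(F_0))=o(\mu(F))$.
\item $\rho(z,v_1)\le\delta$, by \eqref{eq:cost}.
\item $\Pr[z\mid q]\le r^{b(\alpha-t)+O(\eta)}\mu(z)$, by Lemma \ref{lem:cloud}.
\end{itemize}
Fix $q$ for which they hold with conditional probability at least $1/3$. By the last item, the endpoints $z$ that arise in this event have measure at least $r^{-b(\alpha-t)-O(\eta)}$. Each such $z$ lies in $V(F)\subseteq\Sigma_j(x)$, and has $\rho(z,v)\le3\delta$ for every $v$ in the second half of $q_F$. By \eqref{eq:inherit}, $z$ $(j+1)$-sees $q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:core}]
Let $\alpha_0=kt+O(\eta)$ be the exponent in Lemma \ref{lem:start}, and let $\alpha_j=\alpha_0-j\eta$. Let $\Pi_j$ be the set of paths that are $j$-seen from a vertex set of measure at least $r^{-\alpha_j}$. We show by induction that $\mu(\Pi_j)=\Omega(1)$ for every fixed $j$. The case $j=0$ is Lemma \ref{lem:start}.

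Assume the claim for $j$. Lemma \ref{lem:grow} gives $t\le\alpha_j\le kt+O(\eta)$. The function $\alpha-b(\alpha-t)$ is linear in $\alpha$, so
\[
\alpha_j-b(\alpha_j-t)\ge t\cdot\min\{1,\,k-b(k-1)\}-O(\eta).
\]
Recall that $t\ge1/(2k)$ and $b(k-1)<k$. For small $\eta$, the exponent $b(\alpha_j-t)+O(\eta)$ in Lemma \ref{lem:grow} is therefore at most $\alpha_{j+1}$. If $\mu(\Pi_{j+1})<\mu(\Pi_j)/2$ for infinitely many $r$, then the lemma applied to $\Pi_j\setminus\Pi_{j+1}$ finds a path of $\Pi_{j+1}$ in that set, which is absurd. This completes the induction.

Consequently $\alpha_j\ge t$ for every $j$, although $\alpha_j\to-\infty$.
\end{proof}

\section{New Preservers and Hopsets for Directed Graphs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that for infinitely many $n$ the systems in Lemma \ref{lem:red} can have size at least $n^{1+D}$, where $D>0$ is fixed. Then $(1,\lambda,D)$ is feasible. Theorem \ref{thm:rigid} gives $\lambda+(\sqrt\lambda+\sqrt D)^2\le1$. Hence
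\[
1+D\le1+\big(\sqrt{1-\lambda}-\sqrt\lambda\big)^2=2-2\sqrt{\lambda(1-\lambda)} .
\]
So Lemma \ref{lem:red} applies with $U=n^{2-2\sqrt{\lambda(1-\lambda)}+o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pres}]
Add the missing edges of the $p$ pairs to the spanner of Theorem \ref{thm:main}. The result has at most $n^{2-2\sqrt{\lambda(1-\lambda)}+o(1)}+n^{x+\lambda}$ edges. For $x\le1/2$, take $\lambda=1/2$. For $1/2<x<2$, the two exponents agree at
\[
\lambda=\big(4-x-2\sqrt{3x-1-x^2}\big)/5,
\]
where they equal $\psi(x)$. The case $x=2$ is trivial. Since $\psi$ is continuous and nondecreasing, the $o(1)$ term can be taken uniform in $x$.

Finally, $\psi$ is convex on $[1/2,2]$, with $\psi(1/2)=1$, $\psi(1)=6/5$ and $\psi(2)=2$. The two chords through these points give the simplified bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hop}]
The case $\lambda=1/5$ is Theorem \ref{thm:main}. For larger $\lambda$ we follow Lemma 3.1 of \cite{KP22b}. Let $s=\lfloor n^{(5\lambda-1)/4}/\log n\rfloor$, and fix a shortest path for every reachable pair. Random sampling gives $n'=\Theta(n\log n/s)$ \emph{landmarks} that meet every $s$ consecutive vertices of each fixed path.

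Join two landmarks, with weight equal to their distance, if some shortest path between them has at most $s$ edges. By Theorem \ref{thm:main}, this graph has an $((n')^{1/5},\epsilon)$-hopset with $(n')^{6/5+o(1)}=(n/\beta)^{3/2}n^{o(1)}$ edges. Each edge of the landmark graph expands into at most $s$ edges of $G$, and each fixed path has at most $2s$ edges outside the portion between its first and last landmarks. So the same edges form a hopset for $G$, with hopbound $s((n')^{1/5}+2)\le\beta$.
\end{proof}

\head{Distance from the Lower Bound.} The lower bound exponent of \cite{CE06,AB18} is piecewise linear in $x$. Its breakpoints are $x=2j/(j+2)$ for $j\ge1$, where it equals $x+2/((j+1)(j+2))$. As $\psi$ is convex, the gap is largest at a breakpoint. For $j\le4$, direct evaluation shows that it is below $0.036$. For $j\ge5$, the same follows from $\psi(x)-x\le(2-x)^2/4$.

\appendix
\section{Missing Proofs}\label{app}

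\begin{proof}[Proof of Lemma \ref{lem:reg}]
Delete the paths with fewer than half the average number of vertices. This loses at most half of the incidences.

Let $\sigma=(\log r)^{-1/2}$. For an interval $J$ of integers, let $n_q(J)$ count the vertices of $q$ with time in $J$. On each path, choose $J$ to maximize $n_q(J)/|J|^\sigma$, and drop the vertices with times outside $J$. Comparing $J$ with the whole time range shows that an $r^{-O(\sigma)}=r^{-o(1)}$ fraction of the path survives. Comparing it with a subinterval $J'$ gives
\begin{equation}\label{eq:frost}
n_q(J')\le(|J'|/|J|)^\sigma\,n_q(J).
\end{equation}
Keep only the paths with $T/2<|J|\le T$, for the power of two $T$ that retains the most incidences. This loses a factor $O(\log r)$.

Call the result $S_1$, and put $d=\|S_1\|/(4|V|)$. As in the cleaning lemma of \cite{BHT23}, repeatedly delete vertices of degree less than $d$, and paths that have less than a quarter of their size in $S_1$. Each kind of deletion removes at most $\|S_1\|/4$ incidences in total. The remaining system satisfies (R1).

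For (R2), take $\gamma_0=\exp(-(\log r)^{3/4})$. Since $T\ge r^{L-o(1)}$, the times within $\gamma_0T$ of a given time form an interval of at most $3\gamma_0T$ integers. By \eqref{eq:frost}, such an interval contains at most a $4(6\gamma_0)^\sigma=o(1)$ fraction of any remaining path.
\end{proof}

\end{document}
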